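\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{dt}[thry]{Definition}
\theoremstyle{remark}
\newtheorem{re}[thry]{Remark}
\newtheorem{ex}[thry]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\we}{{\vee\vee}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
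\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[A continuity theorem on Gauduchon manifolds]{A continuity theorem for families of sheaves on Gauduchon manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every slope semi-stable torsion-free sheaf on a compact Gauduchon manifold determines an ideal Hermite-Einstein connection. We show that in a flat family this ideal connection varies continuously, in the Donaldson-Uhlenbeck sense, over the whole semi-stable locus. The rank and the dimension are arbitrary, and the complex structure and the Gauduchon metric may vary with the sheaf. Buchdahl, Teleman and Toma proved this in rank 2 on a fixed surface.

In dimension at least 3 the Yang-Mills energy is in general not a topological invariant. The main step is a local a priori bound for it, valid for every Gauduchon metric.
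\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Kobayashi-Hitchin correspondence (\cite{D}, \cite{UY}, \cite{Bu}, \cite{LY}), polystable bundles on a compact Gauduchon manifold correspond to Hermite-Einstein connections. The two kinds of objects degenerate in different ways. Bundles degenerate in flat families to torsion-free sheaves. Connections degenerate to \emph{ideal connections}, which consist of a singular connection and a bubbling cycle of codimension 2 (\cite{DK}, \cite{Ti}). To compute limits of connections by complex geometric methods, one has to know that the two notions of limit agree.

On projective surfaces this is due to Li \cite{Li} and Morgan \cite{Mo}. Buchdahl, Teleman and Toma \cite{BTT} proved it for all flat families of rank 2 torsion-free sheaves with fixed determinant on a Gauduchon surface. Greb, Sibley, Toma and Wentworth \cite{GSTW} treated polarised projective manifolds of any dimension, and Chen and Wentworth \cite{CW2} studied projective degenerations. On K\"ahler manifolds, Sibley and Wentworth \cite{SW2} obtained a continuity theorem for semi-stable \emph{bundles}, and Klemyatin \cite{Kl} studied the limits that arise when the K\"ahler class varies. On K\"ahler surfaces, Zhou \cite{Zh} has recently realised Uhlenbeck limits in flat families. He deduced continuity, in any rank, on the closure of the stable locally free locus.

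On a general Gauduchon manifold $(X,\omega)$ of dimension $n$ one meets three difficulties:
\begin{enumerate}
\item Chern-Weil theory bounds the $L^2$ norm of the curvature only under an additional hypothesis, such as $\partial\db\omega^{n-2}=0$ in \cite{NZ} or the Hodge-Riemann condition in \cite{CW1}. In general the energy is unbounded on connected families (Example \ref{twistor}), so it is not clear that an Uhlenbeck limit exists. Even the finiteness of the energy of one stable reflexive sheaf is left open in \cite{Pa}.
\item The ample line bundles and boundedness theorems used in \cite{GSTW} to control singular sets are not available.
\item The semi-stable locus need be neither open nor analytic \cite{BTT}. Thus a semi-stable sheaf need not be a limit of stable ones, and a sequence of semi-stable sheaves need not lie in a holomorphic family of such sheaves.
\end{enumerate}

Our main result, Theorem \ref{CT}, is the continuity theorem with no restriction on the dimension, the rank, the determinant or the Gauduchon metric. The complex structure and the metric may vary, and the convergence is smooth on the whole complement of the singular set of the limit. To our knowledge the result is new already for K\"ahler threefolds, and for rank 3 on non-K\"ahler surfaces. We deduce it from Theorem \ref{AT}, which identifies the limit of \emph{every} almost Hermite-Einstein sequence of metrics on sheaves tending to a semi-stable sheaf. Proposition \ref{finite} settles the finiteness question of \cite{Pa} when the base is smooth.

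The identification of the limit develops the method of normalised holomorphic maps of \cite{D}, \cite{Mo}, \cite{DW}, \cite{BTT}, and the slicing method of \cite{SW1}. The energy bound comes from a connectedness argument. We show that the energy of an almost Hermite-Einstein sequence has only one possible finite limit, that this limit is attained, and that any two such sequences can be joined by paths of the same kind.

Section \ref{sCT} states the theorems and reduces them to two propositions. The first, proved in section \ref{sB}, concerns sequences of bounded energy. The second, proved in section \ref{sE}, is the energy bound. The analytic lemmas are collected in the appendix, which is independent of the results of sections \ref{sCT}--\ref{sE}.

\section{The continuity theorem}\label{sCT}

Let $X$ be a compact connected complex manifold of dimension $n\geq2$, and let $\omega$ be a Gauduchon metric, so that $\partial\db\omega^{n-1}=0$. Put $P:=i\Lambda\partial\db$; then $\int_X Pf\,\omega^n=0$ for smooth $f$. A Hermitian metric $H$ on a holomorphic bundle has Chern connection $A_H$, curvature $F_H$ and mean curvature $K_H:=i\Lambda F_H$. For two metrics $G$ and $H=Ge^s$ put
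$$\delta(G,H):=|s|=(\tr s^2)^{1/2}.$$
This function is the fibrewise distance in the symmetric space of Hermitian metrics. We fix $q\in(2n,\infty)$, and denote Hausdorff measure by $\cH^d$.

Let $\cF$ be a torsion-free sheaf on $X$, with slope $\mu(\cF)$ and Einstein constant $\lambda(\cF):=2\pi n\,\mu(\cF)/\int_X\omega^n$. The set $\Sing\cF$ where $\cF$ is not locally free has codimension $\geq2$, and $\Sing\cF^\we$ has codimension $\geq3$. Let $\cC(\cF)$ be the codimension 2 support cycle of $\cF^\we/\cF$.

Cover $X$ by finitely many open sets $X_\alpha$ on which $\cF$ has finitely many generators $s_i^\alpha$. Choose real $\rho_\alpha\in C_c^\infty(X_\alpha)$ with $\sum\rho_\alpha^2>0$. The metric on $\cF|_{X\setminus\Sing\cF}$ whose dual norm is
$$|\xi|^2=\sum_{\alpha,i}\rho_\alpha^2\,|\xi(s_i^\alpha)|^2$$
is called a \emph{reference metric}. A function has \emph{logarithmic growth} along $S$ if it is $O(1+|\log\dist(\cdot,S)|)$; for $S=\emptyset$ this means that it is bounded.

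\begin{dt}
A {\rm moderate} metric on $\cF$ is a smooth metric $H$ on $\cF^\we$ over $X\setminus\Sing\cF^\we$ whose distance to a reference metric of $\cF^\we$ has logarithmic growth. It is {\rm admissible} if moreover $K_H\in L^q$.
\end{dt}

For admissible $H$, Proposition \ref{finite} shows that $F_H\in L^2$ and that
$$T(\cF,H):=\frac1{8\pi^2}\tr(F_H\wedge F_H)+[\cC(\cF)]$$
is a closed current. We define the \emph{energy} and the \emph{error} of $H$ by
$$e(H):=\int_XT(\cF,H)\wedge\omega^{n-2},\qquad \eta(H):=\|K_H-\lambda(\cF)\|_{L^q}.$$
Recall the pointwise identity
\begin{equation}\label{HR}
n(n-1)\tr(F_H\wedge F_H)\wedge\omega^{n-2}=(|F_H|^2-|K_H|^2)\,\omega^n.
\end{equation}
If $\eta(H)$ is bounded, it shows that $e(H)$ is bounded below, and that $\|F_H\|^2_{L^2}$ and the mass of $T(\cF,H)$ are at most $C(1+|e(H)|)$.

An \emph{ideal connection} is a pair $(A,\cC)$, taken up to isomorphism. Here $A$ is the Chern connection of an admissible Hermite-Einstein metric on a reflexive sheaf $\cE$, and $\cC$ is an effective cycle of codimension 2. Its \emph{singular set} is $\Sing\cE\cup|\cC|$, and its \emph{current} is $\frac1{8\pi^2}\tr(F_A\wedge F_A)+[\cC]$.

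We use the following existence theorem \cite[Theorem C]{Pa} (see also \cite{BS}, \cite{CZ}): \emph{a stable reflexive sheaf on a compact Gauduchon manifold has a moderate Hermite-Einstein metric.}

\begin{dt}
Let $\cF$ be semi-stable. Let $\cG$ be the graded sheaf of a Jordan-H\"older filtration, that is, of a filtration with stable torsion-free quotients of slope $\mu(\cF)$. The {\rm ideal connection of $\cF$} is $(A,\cC(\cG))$, where $A$ is the Hermite-Einstein connection of $\cG^\we$.
\end{dt}

\begin{re}
This ideal connection does not depend on the choices (compare \cite{BTT}, \cite{GSTW}).
\end{re}
\begin{proof}
A second Jordan-H\"older filtration induces on each quotient $\cQ_i$ of the first a filtration whose non-zero terms have slope $\mu(\cF)$. By stability these terms agree with $\cQ_i$ in codimension 1. Hence one graded piece $\cQ_{ij}$ is a subsheaf of $\cQ_i$ with the same bidual, and the others are supported in codimension $\geq2$. Therefore $\cG^\we$ is the sum of the biduals of the $\cQ_{ij}$ of positive rank. The cycle $\cC(\cG)$ is the sum of their cycles $\cC(\cQ_{ij})$, minus the codimension 2 support cycles of the other $\cQ_{ij}$. By the Zassenhaus lemma this description is symmetric in the two filtrations. The connection is unique by Lemma \ref{bochner}.
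\end{proof}

Now let $\cX\to U$ be a proper holomorphic submersion of complex manifolds, with connected fibres $X_u$ of dimension $n$. Let $\mathscr F$ be a coherent sheaf on $\cX$, flat over $U$, whose restrictions $\cF_u$ to the fibres are torsion-free and non-zero. Put
\begin{align*}
\cU&:=\{(u,\omega)\mid u\in U,\ \omega\text{ is a Gauduchon metric on }X_u\},\\
\cU^\sst&:=\{(u,\omega)\in\cU\mid\cF_u\text{ is slope semi-stable with respect to }\omega\}.
\end{align*}
We identify nearby fibres by smooth local trivialisations of $\cX$, and give the metrics the $C^\infty$ topology. For $b=(u,\omega)\in\cU^\sst$ let $\Phi(b)=(A_b,\cC_b)$ be the ideal connection of $\cF_u$. Denote its singular set by $\Sigma_b$ and its current by $T_b$, and put $e_b:=\int T_b\wedge\omega^{n-2}$.

\begin{thry}[The Continuity Theorem]\label{CT}
The map $\Phi$ is continuous on $\cU^\sst$. More precisely, if $b_k\to b=(u,\omega)$ in $\cU^\sst$, then:
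\begin{enumerate}
\item $T_{b_k}\to T_b$ as currents, with bounded masses.
\item Let $\Omega\Subset X_u\setminus\Sigma_b$ be open. Then $\Omega\cap\Sigma_{b_k}=\emptyset$ for large $k$, and $A_{b_k}\to A_b$ in $C^\infty(\Omega)$ up to unitary isomorphisms.
\end{enumerate}
\end{thry}

For a sequence $b_k=(u_k,\omega_k)\to b=(u,\omega)$ in $\cU$ we write $X:=X_u$, $\cF:=\cF_u$ and $\cF_k:=\cF_{u_k}$. An \emph{almost Hermite-Einstein sequence} is a sequence of admissible metrics $H_k$ on $\cF_k$ with $\eta(H_k)\to0$. All quantities attached to $H_k$ are computed with $\omega_k$.

\begin{thry}\label{AT}
Let $b_k\to b$ in $\cU$, and suppose only that $b\in\cU^\sst$. Then almost Hermite-Einstein sequences exist, and every such sequence $(H_k)$ has the following properties:
\begin{enumerate}
\item $T(\cF_k,H_k)\to T_b$ with bounded masses. In particular $e(H_k)\to e_b$.
\item $A_{H_k}\to A_b$ uniformly on every $\Omega\Subset X\setminus(\Sigma_b\cup\Sing\cF)$, up to unitary isomorphisms.
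\end{enumerate}
\end{thry}
\begin{proof}
Proposition \ref{energy} gives the existence and shows that $e(H_k)$ is bounded. Proposition \ref{bounded} then gives (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{CT}]
Apply Theorem \ref{AT} to the constant sequence at $b_k$. We obtain metrics $H_{k,j}$ on $\cF_k$ with $\eta(H_{k,j})\to0$, $T(\cF_k,H_{k,j})\to T_{b_k}$ and $e(H_{k,j})\to e_{b_k}$ as $j\to\infty$. Put $H_k:=H_{k,j(k)}$. If $j(k)$ grows fast enough, then $(H_k)$ is almost Hermite-Einstein, $e(H_k)-e_{b_k}\to0$, and $T(\cF_k,H_k)-T_{b_k}\to0$ on a countable dense set of test forms. Theorem \ref{AT} and (\ref{HR}) give (1).

Let $x\notin\Sigma_b$. Since $T_b$ is smooth near $x$, (1) and (\ref{HR}) give
$$\limsup_{k\to\infty}\ r^{4-2n}\Big(\int_{B(x,r)}|F_{A_{b_k}}|^2+\vol\big(\cC_{b_k}\cap B(x,r)\big)\Big)=O(r^4).$$
Use Lelong's lower bound for the volume of analytic sets, and Proposition \ref{epsreg}. They show that $x$ has a neighbourhood which misses $\Sigma_{b_k}$ for large $k$, and on which the curvatures are bounded in $L^q$. By Uhlenbeck's compactness theorem (\cite{U}, \cite{We}) and elliptic regularity, every subsequence of $(A_{b_k})$ has a subsequence converging smoothly, up to gauge, to a connection $A'$ on $X\setminus\Sigma_b$.

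Exhaust $X\setminus(\Sigma_b\cup\Sing\cF)$ by compact sets $\overline\Omega_k$, so slowly that $\overline\Omega_k$ misses $\Sigma_{b_k}\cup\Sing\cF_k$. Increasing $j(k)$, we may assume that $A_{H_k}$ is uniformly $1/k$-close to $A_{b_k}$ on $\Omega_k$, up to gauge. By Theorem \ref{AT} (2), $A'$ and $A_b$ are then isomorphic outside $\Sing\cF$. A parallel isomorphism between smooth connections extends across an analytic set of codimension $\geq2$. Hence $A'\simeq A_b$, which proves (2).
\end{proof}

\begin{re}
For a product $\cX=U\times X$ the base $U$ may be any complex space. Indeed, a convergent sequence in $U$ has a subsequence which lifts to a convergent sequence in a desingularisation of $U_{\rm red}$, and flatness is preserved by base change. For $n=2$, conditions (1) and (2) of Theorem \ref{CT} express Donaldson-Uhlenbeck convergence \cite{DK}. Taking rank 2, and fixing the metric and the determinant, one recovers the main theorem of \cite{BTT}.
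\end{re}

\begin{ex}\label{twistor}
Let $X=\cO_{\mathbb P^1}(1)^{\oplus2}/\mathbb Z^4$ be the twistor space of a flat 4-torus $T^4$. The sections $u\in\C^4$ of $\cO(1)^{\oplus2}$ define a flat family of smooth curves $Y_u\subset X$. Their ideal sheaves are stable of rank 1, and have energy $\vol(Y_u)$. Under the diffeomorphism $X\simeq\mathbb P^1\times T^4$, the curve $Y_{tu}$ ($t\in\mathbb R$) is the graph of $tf_u$ for a map $f_u:\mathbb P^1\to\mathbb R^4$. For general $u$ this map is non-constant, and $\vol(Y_{tu})\to\infty$ as $t\to\infty$. Thus the energy bound can only be local on $U$.
\end{ex}

\section{Sequences of bounded energy}\label{sB}

\subsection{The difficulty}

In this section we prove:

\begin{pr}\label{bounded}
Let $b_k\to b\in\cU^\sst$, and let $(H_k)$ be an almost Hermite-Einstein sequence with $e(H_k)$ bounded. Then conclusions {\rm(1)} and {\rm(2)} of Theorem \ref{AT} hold.
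\end{pr}

Let $\cV$ be the sheaf defined by an Uhlenbeck limit. As in \cite{Mo} and \cite{BTT}, there are almost holomorphic isomorphisms $g_k$ from $\cF$ to $\cV$ on large open sets, and a normalised limit of the $g_k$ is a non-zero morphism $\cF\to\cV$. In higher rank this morphism detects only one quotient of $\cF$. We normalise \emph{each exterior power} of $g_k$ separately. The limits determine a whole filtration of $\cF$, and also the homotopy class of $g_k$. This homotopy class determines the bubbling multiplicities.

\subsection{The proof}

By flatness, local free resolutions of $\mathscr F$ restrict to resolutions of the $\cF_u$. Hence $\det\mathscr F$ restricts to $\det\cF_u$, and $\lambda(\cF_k)\to\lambda(\cF)$. Moreover $\Sing\mathscr F\cap X_u=\Sing\cF_u$. Parallel transport for a connection on the locally free part of $\mathscr F$ gives smooth isomorphisms $\iota_k:\cF\to\cF_k$. They are defined over any given compact subset of $X\setminus\Sing\cF$ once $k$ is large.

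Let $h_k$ and $h$ be the reference metrics of $\cF_k$ and $\cF$ obtained from fixed generators of $\mathscr F$ and fixed cut-off functions near $X$. Under $\iota_k$, the holomorphic structures and the metrics $h_k$ converge smoothly to those of $(\cF,h)$.

The following lemma does not assume an energy bound. It will be used again in section \ref{sE}.

\begin{lm}\label{slice}
Let $b_k\to b$ in $\cU$, and let $H_k$ be admissible metrics on $\cF_k$ with $\eta(H_k)$ bounded. Let $\cG$ be the graded sheaf of a filtration of $\cF$ with torsion-free quotients, and let $G$ be an admissible metric on $\cG$. Let $Z\supset\Sing\cG$ be closed, with $\cH^{2n-4}(Z)<\infty$. Suppose that over every $\Omega\Subset X\setminus Z$ there are, for large $k$, smooth isometries $\phi_k:(\cF_k,H_k)\to(\cG,G)$ such that
\begin{enumerate}[\rm(a)]
\item $\phi_{k*}A_{H_k}\to A_G$ weakly in $W^{1,q}$;
\item $\phi_k\iota_k$ is homotopic, through bundle isomorphisms, to the isomorphism given by a smooth splitting of the filtration.
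\end{enumerate}
Then $T_k:=T(\cF_k,H_k)$ has bounded mass and converges to $T:=T(\cG,G)$.
\end{lm}
\begin{proof}
We first recall the relative Chern number. Let $W\subset\C^2$ be a closed ball. Let $\cA$ be a coherent sheaf near $W$ which is locally free near $\partial W$, and let $\theta$ be a smooth frame of $\cA|_{\partial W}$. A finite locally free resolution of $\cA$, augmented by $\theta$, is exact on $\partial W$ and defines a class in $K(W,\partial W)$. Let $\nu(\cA,\theta)$ be the number $-\mathrm{ch}_2$ of this class. It is invariant under homotopies of these data and additive in exact sequences, and it equals $-1$ for the structure sheaf of a point. So if $\cA$ is torsion-free and $A$ is a connection on $\cA^\we$, then
\begin{equation}\label{CS}
\frac1{8\pi^2}\int_W\tr(F_A\wedge F_A)+\mathrm{length}(\cA^\we/\cA)=\nu(\cA,\theta)+\int_{\partial W}\mathrm{cs}_\theta(A),
\end{equation}
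where $\mathrm{cs}_\theta$ is the Chern-Simons form in the frame $\theta$.

Work in a holomorphic product chart of $\cX$ on which $\mathscr F$ has a finite free resolution, with fibre coordinates $(z,w)\in\C^2\times\C^{n-2}$. Suppose that $Y=\{t_0\leq|z|\leq t_1\}\times\Delta$ misses $Z$, where $\Delta$ is a closed ball. Let $\chi$ be a smooth function equal to 1 on $[0,t_0]$ and to 0 on $[t_1,\infty)$. Let $v$ be a smooth form of top degree supported in $\Delta$. We claim that
\begin{equation}\label{test}
\langle T_k-T,\ \chi(|z|)\,v(w)\rangle\to0.
\end{equation}

For almost every $w$, the slices $W_{t,w}=\{|z|\leq t\}\times\{w\}$ with $t\in[t_0,t_1]$ have the following properties for all large $k$. They miss $\Sing\cF_k^\we$ and $\Sing\cG^\we$, and they meet $\Sing\cF_k$ and $\Sing\cG$ in finite sets. The sheaves $\cF_k^\we/\cF_k$ and $\cG^\we/\cG$ are flat over $\Delta$ along them, by generic flatness \cite{Fr}; hence so are $\cF_k$, $\cG$ and $\cF$. The lengths of the first two sheaves on the slice are its intersection numbers with $\cC(\cF_k)$ and $\cC(\cG)$.

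Choose a frame $\theta$ of $\cG|_Y$. The resolution of $\mathscr F$ restricts to resolutions on these slices. By homotopy invariance, (b) and additivity,
$$\nu(\cF_k|_{W_{t,w}},\phi_k^{-1}\theta)=\nu(\cF|_{W_{t,w}},(\phi_k\iota_k)^{-1}\theta)=\nu(\cG|_{W_{t,w}},\theta).$$
Subtract the formulae (\ref{CS}) for $\cF_k$ and $\cG$, and integrate against $-\chi'(t)\,dt\,v(w)$. The left side becomes the pairing in (\ref{test}). The right side is an integral over $Y$ of a difference of Chern-Simons forms, and it tends to 0 by (a). This proves the claim.

Let $m_k$ be the maximum of 1 and the mass of $T_k$. Let $R$ be a subsequential limit of $(T_k-T)/m_k$. It is a closed $(2,2)$-current of finite mass, and it is supported in $Z$ by (a). We show that $R=0$.

Let $p$ be a linear projection from a chart onto $\C^{n-2}$. For almost all $w$ the set $Z\cap p^{-1}(w)$ is finite \cite[2.10.25]{Fe}, and the slice of $R$ at $w$ is a measure supported in this set \cite[4.3.1--2]{Fe}. Each point of the set can be isolated by a region $Y$ as above. By (\ref{test}), $R$ annihilates all the corresponding forms $\chi v$, so the slice has no mass at that point. Thus almost all slices vanish, and $R\wedge p^*d\vol=0$ by \cite[4.3.2]{Fe}. The forms $p^*d\vol$ span the constant forms of type $(n-2,n-2)$, so $R=0$.

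If $m_k\to\infty$ along a subsequence, then (\ref{HR}) gives $\int R\wedge\omega^{n-2}>0$, a contradiction. Hence $(m_k)$ is bounded and $T_k\to T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
It suffices to show that every subsequence has a subsequence with the stated properties, so we pass to subsequences freely. Put $\mu:=\mu(\cF)$.

\smallskip\noindent\emph{Step 1. The Uhlenbeck limit.}
By (\ref{HR}) we may assume that the measures $|F_{H_k}|^2d\vol$ converge to a finite measure $m$. Take $\eps_0$ from Proposition \ref{epsreg}, fix a small $r_1>0$, and put
$$Z_0:=\Sing\cF\cup\{x\mid r^{4-2n}m(\bar B(x,r))\geq\eps_0/2\text{ for all }r\leq r_1\}.$$
This set is closed, and $\cH^{2n-4}(Z_0)<\infty$ by the Vitali covering lemma. Outside $Z_0$ the curvatures are locally bounded in $L^q$, by Proposition \ref{epsreg}.

Uhlenbeck's theorem gives a Hermitian bundle $V$ on $X\setminus Z_0$, a connection $A$ on it, and smooth isometries $\phi_k:\cF_k\to V$ over an exhaustion, such that $\phi_{k*}A_{H_k}\to A$ weakly in $W^{1,q}_{\rm loc}$. The convergence is therefore locally uniform. The connection $A$ is integrable and Hermite-Einstein with constant $\lambda(\cF)$, so we may take it smooth, and $F_A\in L^2$. By Lemma \ref{bochner}, $V$ extends to a polystable reflexive sheaf $\cV$ of slope $\mu$. Put $g_k:=\phi_k\iota_k$.

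\smallskip\noindent\emph{Step 2. Limits of the exterior powers.}
For $1\leq p\leq\rk\cF$ let $\tau_{k,p}$ be the squared norm of the identity $\wedge^p(\cF_k,h_k)\to\wedge^p(\cF_k,H_k)$. Locally it is comparable, uniformly in $k$, with
$$N=\sum|s_{i_1}\wedge\dots\wedge s_{i_p}|^2_{H_k},$$
where the $s_i$ are local generators of $\mathscr F$. One has $P\log N\geq-p|K_{H_k}|$. This holds across $\Sing\cF_k$ by Lemma \ref{max}. Since $K_{H_k}$ is bounded in $L^q$, we can solve $Pf=p|K_{H_k}|$ locally with $f$ uniformly bounded. Then $Ne^f$ is $P$-subharmonic. The mean value inequality, applied on a finite cover, gives
$$c_{k,p}^2:=\sup\tau_{k,p}\leq C\int\tau_{k,p}<\infty.$$
The maps $\wedge^pg_k/c_{k,p}$ are locally bounded, and they satisfy Cauchy-Riemann equations whose coefficients converge locally uniformly. By elliptic estimates we may assume that they converge, locally uniformly on $X\setminus Z_0$, to holomorphic maps
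$$\sigma^{(p)}:\wedge^p\cF\to\wedge^pV.$$
The last inequality and dominated convergence show that $\sigma^{(p)}\neq0$.

\smallskip\noindent\emph{Step 3. The filtration.}
By induction on $j$ we construct:
\begin{itemize}
\item subsheaves $\cF=\cS_0\supset\dots\supset\cS_j$ whose quotients $\cQ_i=\cS_{i-1}/\cS_i$ are torsion-free of slope $\mu$ and of rank $p_i>0$;
\item a parallel orthogonal decomposition $\cV=\cV_1\oplus\dots\oplus\cV_j\oplus\cV'$;
\item injections $\sigma_i:\cQ_i\to\cV_i$ which are isomorphisms in codimension 1;
\item positive numbers $t_{k,i}$.
\end{itemize}
Let $Z$ be the union of $Z_0$ and the supports of the cokernels of the $\sigma_i$. Over $X\setminus Z$, split the filtration $h$-orthogonally. We require a factorisation
\begin{equation}\label{LDU}
g_k=L_k\diag(a_{k,1},\dots,a_{k,j},D_k)\,M_k,\qquad D_k:\cS_j\to\cV',
\end{equation}
such that, locally uniformly on $X\setminus Z$ and for all $i\leq j$,
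$$L_k\to1,\qquad M_k\to1,\qquad a_{k,i}/t_{k,i}\to\sigma_i,\qquad D_k/t_{k,i}\to0.$$

For $j=0$ take $D_k=g_k$. Suppose that stage $j$ is complete and $\cS_j\neq0$. Put $p=p_1+\dots+p_j$. The $(p+1)$-st exterior power of the middle factor in (\ref{LDU}) is block diagonal, and one block is
$$\det a_{k,1}\otimes\dots\otimes\det a_{k,j}\otimes D_k.$$
In every other block some factors $a_{k,i}$ are replaced by further factors $D_k$. These blocks are therefore $o(|D_k|\prod_i t_{k,i}^{p_i})$. Put $t_{k,j+1}:=c_{k,p+1}/\prod_it_{k,i}^{p_i}$. By Step 2, $D_k/t_{k,j+1}$ converges locally uniformly to a map $\sigma:\cS_j\to\cV'$, and $\sigma^{(p+1)}$ consists of the single block
$$\det\sigma_1\otimes\dots\otimes\det\sigma_j\otimes\sigma.$$
Hence $\sigma\neq0$, and so $t_{k,j+1}/t_{k,i}\to0$ for $i\leq j$. Moreover $\sigma$ is holomorphic, because $\det(\cF/\cS_j)\otimes\cS_j$ is a holomorphic quotient of $\wedge^{p+1}\cF$ outside $Z$. Since $\cV'$ is reflexive and $\cH^{2n-2}(Z)=0$, the map $\sigma$ extends to $X$ \cite{Shi}.

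The sheaves $\cS_j$ and $\cV'$ are semi-stable of slope $\mu$. So the image of $\sigma$ and its saturation $\cV_{j+1}$ both have slope $\mu$, and they agree in codimension 1. By Lemma \ref{bochner}, $\cV_{j+1}$ is a parallel direct summand. Put $\cS_{j+1}:=\ker\sigma$, let $\sigma_{j+1}$ be the induced injection, and enlarge $Z$ accordingly. In the new splittings $D_k/t_{k,j+1}\to\diag(\sigma_{j+1},0)$. The identity
$$\begin{pmatrix}a&x\\y&d\end{pmatrix}=\begin{pmatrix}1&0\\ya^{-1}&1\end{pmatrix}\begin{pmatrix}a&0\\0&d-ya^{-1}x\end{pmatrix}\begin{pmatrix}1&a^{-1}x\\0&1\end{pmatrix},$$
applied to $D_k$, gives (\ref{LDU}) at stage $j+1$. The construction ends when $\cS_j=0$.

\smallskip\noindent\emph{Step 4. Conclusion.}
Put $\cG:=\bigoplus\cQ_i$, and identify $\cG^\we$ with $\cV$ by $\bigoplus\sigma_i$. Write each $\cV_i$ as a sum of stable sheaves, and intersect $\cQ_i$ with the partial sums. This refines our filtration to a Jordan-H\"older filtration. The bidual of the graded sheaf is unchanged, and so is its cycle, by additivity of lengths. By Lemma \ref{bochner}, the metric of $V$ differs from an admissible Hermite-Einstein metric of $\cG^\we$ by a parallel automorphism. So it extends to an admissible metric, and $(A,\cC(\cG))=\Phi(b)$.

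By (\ref{LDU}), on each compact subset of $X\setminus Z$ and for large $k$, the map $g_k$ is homotopic to $\bigoplus\sigma_i$. Lemma \ref{slice} gives $T(\cF_k,H_k)\to T_b$. By (\ref{HR}), $m$ then has locally bounded density with respect to the volume outside $\Sigma_b$. Hence $Z_0\subset\Sigma_b\cup\Sing\cF$, and Step 1 gives conclusion (2).
\end{proof}

\section{Arbitrary sequences}\label{sE}

\subsection{The difficulty}

It remains to prove:

\begin{pr}\label{energy}
Let $b_k\to b\in\cU^\sst$. Then almost Hermite-Einstein sequences exist, and each of them has bounded energy.
\end{pr}

The energies of two metrics differ by the pairing of a Bott-Chern form with $i\partial\db\omega^{n-2}$. Proposition \ref{finite} estimates this pairing by the distance between the metrics. When $\cF$ is not stable, however, the distance from $H_k$ to every multiple of $h_k$ may tend to infinity.

We therefore argue indirectly. We first construct \emph{one} almost Hermite-Einstein sequence of bounded energy. We then join it to the given sequence by paths along which the error stays small. If the energy of the given sequence were unbounded, we could stop these paths at a fixed energy greater than $e_b$, which Proposition \ref{bounded} forbids.

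\subsection{The proof}

Let $g$ be a moderate metric and $\eps>0$. By Proposition \ref{resolvent}, the perturbed equation of Uhlenbeck and Yau \cite{UY},
$$K_H-\lambda+\eps\log(g^{-1}H)=0,\qquad\lambda=\lambda(\cF),$$
has a unique moderate solution $H=R_\eps g$. It is admissible, with $\eta(R_\eps g)=\eps\|\delta(g,R_\eps g)\|_{L^q}$. For admissible $G$, Lemma \ref{compare} gives
\begin{equation}\label{R1}
(\eps-P)\,\delta(G,R_\eps g)\leq\eps\,\delta(G,g)+|K_G-\lambda|.
\end{equation}
By Lemma \ref{max} and the triangle inequality, it follows that
\begin{equation}\label{R2}
\eta(R_\eps g)\leq\eta(G)+2\eps\|\delta(G,g)\|_{L^q},\qquad\sup\delta(G,R_1G)\leq C\eta(G).
\end{equation}

\begin{lm}\label{transplant}
Let $b_k\to b$ in $\cU$, and let $G$ be an admissible metric on $\cF$. Then there are admissible metrics $G_k$ on $\cF_k$ with $\eta(G_k)\to\eta(R_1G)$ and $e(G_k)\to e(R_1G)$.
\end{lm}
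\begin{proof}
Choose cut-off functions $\chi_k$ with compact support in $X\setminus\Sing\cF$, equal to 1 on an exhaustion of this set. Consider the metric which lies at parameter $\chi_k$ on the fibrewise geodesic from $h_k$ to $\iota_{k*}G$. Since $\delta(h,G)\in L^{2q}$, its distance to $h_k$ is bounded in $L^{2q}$, provided the supports grow slowly enough. In a sufficiently small neighbourhood of $\Sing\cF_k$, interpolate in the same way between this metric and a reference metric of $\cF_k^\we$. We obtain moderate metrics $\tilde h_k$ on $\cF_k$ such that $\delta(h_k,\tilde h_k)$ is bounded in $L^{2q}$, and $\iota_k^*\tilde h_k\to G$ smoothly outside $\Sing\cF$.

Put $G_k:=R_1\tilde h_k$. Let $\varphi_k$ be the function attached to $h_k$ in (\ref{ref}). Lemma \ref{compare} and (\ref{ref}) give
$$(1-P)\big(\delta(h_k,G_k)+C_2\varphi_k\big)\leq\delta(h_k,\tilde h_k)+C$$
outside $\Sing\cF_k$. By Lemma \ref{max}, $\delta(h_k,G_k)\leq C-C_2\varphi_k$, with constants independent of $k$. Therefore $|K_{G_k}-\lambda(\cF_k)|=\delta(\tilde h_k,G_k)$ is bounded in $L^{2q}$, and locally uniformly bounded outside $\Sing\cF$.

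By Lemma \ref{interior} and elliptic regularity, every subsequence of $(\iota_k^*G_k)$ has a subsequence converging smoothly on $X\setminus\Sing\cF$. The limit solves the equation defining $R_1G$, and its distance to $R_1G$ has logarithmic growth. By Lemmas \ref{compare} and \ref{max} it equals $R_1G$. The $L^{2q}$ bound now gives the convergence of the errors. Lemma \ref{slice}, applied to the trivial filtration, gives the convergence of the energies.
\end{proof}

\begin{lm}\label{start}
If $b_k\to b\in\cU^\sst$, there is an almost Hermite-Einstein sequence $(G_k)$ with $e(G_k)\to e_b$.
\end{lm}
\begin{proof}
Let $\cF^1\subset\dots\subset\cF^l=\cF$ be a Jordan-H\"older filtration, with graded sheaf $\cG$. Let $G$ be an admissible Hermite-Einstein metric on $\cG$. Then $R_1G=G$ and $e(G)=e_b$.

Let $t$ be the coordinate on $\C$, and let $p:\C\times X\to X$ be the projection. The Rees sheaf $\sum_it^ip^*\cF^i\subset p^*\cF$ is flat over $\C$. Its fibre is $\cG$ at $t=0$, and $\cF$ elsewhere. Lemma \ref{transplant}, applied to this family with $\omega$ fixed, gives admissible metrics $G^j$ on $\cF$ with $\eta(G^j)\to0$ and $e(G^j)\to e_b$.

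By (\ref{HR}) their curvatures are bounded in $L^2$. By (\ref{R2}) and Proposition \ref{finite} (2), we also have $\eta(R_1G^j)\to0$ and $e(R_1G^j)\to e_b$. Now apply Lemma \ref{transplant} to each $G^j$ and the family $\mathscr F$, and take a diagonal sequence.
\end{proof}

\begin{lm}\label{path}
Let $G$, $H$ be admissible metrics on the same sheaf, and let $\eta_0>\max(\eta(G),\eta(H))$. Then $G$ and $H$ are joined by a path of admissible metrics of error at most $\eta_0$, along which the energy is continuous.
\end{lm}
\begin{proof}
By Proposition \ref{finite} (2), $\delta(G,H)$ is bounded, and it suffices to find such a path which is continuous for the distance $\sup\delta$.

First consider $\eps\mapsto R_\eps G$. Its error is at most $\eta(G)$, by (\ref{R2}). Lemmas \ref{compare} and \ref{max} give
$$\sup\delta(R_\eps G,R_{\eps'}G)\leq\eps^{-1}|\eps-\eps'|\,\sup\delta(G,R_{\eps'}G),$$
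so this path is continuous. By (\ref{R1}) and Lemma \ref{max}, it tends to $G$ as $\eps\to\infty$. Thus, for every $\eps>0$, we can join $G$ to $R_\eps G$, and likewise $H$ to $R_\eps H$.

Let $G_t$, $t\in[0,1]$, be the fibrewise geodesic from $G$ to $H$. The same two lemmas give
$$\sup\delta(R_\eps G_t,R_\eps G_{t'})\leq|t-t'|\sup\delta(G,H).$$
By (\ref{R2}), $\eta(R_\eps G_t)\leq\eta(G)+2\eps\|\delta(G,H)\|_{L^q}$, which is less than $\eta_0$ for small $\eps$. So $t\mapsto R_\eps G_t$ completes the path.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Take $(G_k)$ from Lemma \ref{start}, and let $(H_k)$ be any almost Hermite-Einstein sequence. Suppose that $e(H_k)>e_b+1$ along a subsequence. For large $k$ we have $e(G_k)<e_b+1$. By Lemma \ref{path} there is then an admissible metric $H'_k$ on $\cF_k$ with
$$e(H'_k)=e_b+1,\qquad\eta(H_k')\leq\eta(G_k)+\eta(H_k)+1/k.$$
This is an almost Hermite-Einstein sequence of bounded energy. Proposition \ref{bounded} gives $e(H'_k)\to e_b$, a contradiction.
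\end{proof}

\section{Appendix}

Constants which depend only on $(X,\omega)$ and on the rank can be chosen uniformly along a convergent sequence in $\cU$.

\subsection{Reference metrics and the maximum principle}

Let $h$ be a reference metric of a torsion-free sheaf $\cF$. Any two local systems of generators are holomorphic combinations of each other, so $|\xi(s^\alpha_i)|\leq C|\xi|$ on the support of $\rho_\alpha$. For holomorphic $f$, the Cauchy-Schwarz inequality gives $i\partial\db(\rho_\alpha^2|f|^2)\geq-C|f|^2\omega$. Hence $i\partial\db|\xi|^2\geq-C|\xi|^2\omega$ for all local holomorphic sections $\xi$ of the dual. This means that $iF_h\geq-C\omega$ in the sense of Griffiths.

Write $\det h=e^{-\varphi}h_{\det}$, where $h_{\det}$ is a smooth metric on $\det\cF$. Locally $e^\varphi$ is comparable with the sum of the squared norms of the maximal exterior products of the generators. Their common zero set is $\Sing\cF$. We may thus assume $\varphi\leq-1$, and by the \L ojasiewicz inequality $-\varphi$ is comparable with $1+|\log\dist(\cdot,\Sing\cF)|$. The curvature bound shows that $\varphi$ is quasi-plurisubharmonic, and that
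\begin{equation}\label{ref}
|F_h|+|K_h|\leq C_1+C_2P\varphi\quad\text{on }X\setminus\Sing\cF.
\end{equation}
If $h'$ is a reference metric of $\cF^\we$, then $h'\leq Ch$. Comparing determinants shows that $\delta(h,h')$ has logarithmic growth.

For the metrics $h_k$ of section \ref{sB}, take $h_{\det}$ from a smooth metric on $\det\mathscr F$. Then $C_1$ and $C_2$ are independent of $k$. The functions $\varphi_k$ are uniformly quasi-plurisubharmonic and converge outside $\Sing\cF$. They are therefore bounded in $L^p$ for every $p<\infty$.

Let $S\subset X$ be analytic of codimension $\geq c$. Its $r$-neighbourhood $N_r$ is covered by $O(r^{2c-2n})$ balls of radius $r$, so it has volume $O(r^{2c})$. We denote by $\chi_r$ a cut-off function equal to 0 on $N_r$ and to 1 outside $N_{2r}$, with $|\nabla^j\chi_r|\leq Cr^{-j}$ for $j=1,2$.

\begin{lm}\label{max}
Let $S$ be analytic of codimension $\geq2$, let $\eps\geq0$ and $v\in L^q$. Suppose that $f$ has logarithmic growth along $S$ and that $(\eps-P)f\leq v$ weakly outside $S$. Then this inequality holds across $S$; this assertion is local. If it holds on $X$ and $\eps>0$, then $f\leq(\eps-P)^{-1}v$. Moreover:
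\begin{enumerate}
\item $\eps(\eps-P)^{-1}$ has norm at most 1 on $L^p$, for $1\leq p\leq\infty$.
\item $(\eps-P)^{-1}$ is bounded from $L^q$ to $L^\infty$, and $\|(\eps-P)^{-1}v\|_{L^\infty}\to0$ as $\eps\to\infty$.
\end{enumerate}
\end{lm}
\begin{proof}
Multiply a non-negative test function by $\chi_r$. The terms containing derivatives of $\chi_r$ contribute $O(r^2|\log r|)$, which proves the first assertion. By the maximum principle, $(\eps-P)^{-1}$ preserves positivity, which proves the second. The operator $\eps(\eps-P)^{-1}$ fixes constants and, by the Gauduchon condition, preserves integrals. This gives (1). The bound in (2) follows from $W^{2,q}\subset L^\infty$, and by positivity it is uniform for $\eps\geq1$. The limit follows from (1) by approximating $v$ in $L^q$ with bounded functions.
\end{proof}

\subsection{Identities for pairs of metrics}

We recall Donaldson's computation \cite{D}. Let $H=Ge^s$ and $H_t=Ge^{ts}$, and put
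$$\theta_t:=i\tr(\partial_{H_t}s\wedge\db s)\geq0.$$
From $\frac d{dt}F_{H_t}=\db\partial_{H_t}s$ one gets
$$\frac d{dt}\tr(s\,iF_{H_t})=\theta_t-\frac12i\partial\db|s|^2,\qquad
\frac d{dt}\tr(F_{H_t}\wedge F_{H_t})=2i\partial\db\tr(s\,iF_{H_t}).$$
Integration in $t$ gives
\begin{gather}
\int_0^1\Lambda\theta_t\,dt=\frac12P|s|^2+\tr\big(s(K_H-K_G)\big),\label{id1}\\
\tr(F_H\wedge F_H)-\tr(F_G\wedge F_G)=2i\partial\db\gamma,\qquad\gamma:=\tr(s\,iF_G)+\int_0^1(1-t)\theta_t\,dt.\label{id2}
\end{gather}
For $\eps\geq0$ put $\Psi_g(H):=K_H-\lambda+\eps\log(g^{-1}H)$.

\begin{lm}\label{compare}
Any four smooth metrics $G$, $H$, $g$, $g'$ satisfy, in the weak sense,
$$(\eps-P)\,\delta(G,H)\leq\eps\,\delta(g,g')+|\Psi_g(G)|+|\Psi_{g'}(H)|.$$
\end{lm}
\begin{proof}
Since $\partial|s|^2=2\tr(s\,\partial_{H_t}s)$, we have $i\Lambda(\partial|s|\wedge\db|s|)\leq\Lambda\theta_t$. Where $s\neq0$, (\ref{id1}) therefore gives
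$$-P|s|\leq\tr\big(\hat s(K_H-K_G)\big),\qquad\hat s:=s/|s|.$$
Put $v=\log(G^{-1}g)$ and $v'=\log(H^{-1}g')$. Then
$$K_H-K_G=\Psi_{g'}(H)-\Psi_g(G)+\eps(v'-v).$$
The number $\tr(\hat s(v'-v))$ is the derivative at $t=0$ of $\delta(Ge^{tv},He^{tv'})$. This function of $t$ is convex, because the space of metrics has non-positive curvature. So the derivative is at most $\delta(g,g')-\delta(G,H)$. This proves the inequality where $s\ne0$. For the weak inequality, consider $\max(|s|,a)$ and let $a\downarrow0$.
\end{proof}

\begin{pr}\label{finite}
Let $H$ be an admissible metric on $\cF$.
\begin{enumerate}
\item One has $F_H\in L^2$, and $\tr(F_H\wedge F_H)$ is a closed current on $X$.
\item If $G$ is also admissible, then $\delta(G,H)$ is bounded, and
$$|e(H)-e(G)|\leq C\big(\|F_G\|_{L^1}+\|K_H\|_{L^1}\big)\sup\delta(G,H),$$
where $C$ depends only on $(X,\omega)$.
\end{enumerate}
\end{pr}
\begin{proof}
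Put $S=\Sing\cF^\we$. It has codimension $\geq3$, so $\vol N_r=O(r^6)$.

(1) The assertion is local. Let $G$ be the quotient metric given by a local surjection $\cO^N\to\cF^\we$. It is pulled back from a Grassmannian by a meromorphic map. Hence $\tr(F_G\wedge F_G)$ is the direct image of a smooth closed form under a modification, so it is integrable and closed. Moreover $iF_G\geq0$, so $|F_G|$ is dominated by the trace measure of the closed positive current $\tr iF_G$. By Lelong's inequality this current has mass $O(r^{2n-2})$ on balls of radius $r$. Thus $\int_{N_r}|F_G|=O(r^4)$. Also $\int_{N_r}|K_H|=O(r^3)$, since $K_H\in L^2$.

Integrate (\ref{id1}) against a cut-off function which equals 1 on $N_{2r}\setminus N_r$ and is supported in $N_{3r}\setminus N_{r/2}$. Since $\theta_t\geq0$ and $s$ has logarithmic growth, we obtain, on compact subsets,
\begin{equation}\label{tube}
\int_{N_{2r}\setminus N_r}|\gamma|\leq C|\log r|^2\Big(r^{-2}\vol N_{3r}+\int_{N_{3r}}(|F_G|+|K_H|)\Big)=O(r^3|\log r|^2).
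\end{equation}
So $\gamma\in L^1_{\rm loc}$. By (\ref{id2}) and (\ref{tube}), every test form $\psi$ satisfies
$$\lim_{r\to0}\int\chi_r\big(\tr(F_H\wedge F_H)-\tr(F_G\wedge F_G)\big)\wedge\psi=2\int\gamma\wedge i\partial\db\psi.$$
Take $\psi=\rho\,\omega^{n-2}$ with $\rho\geq0$. Then (\ref{HR}) and Fatou's lemma give $F_H\in L^2_{\rm loc}$. It follows that (\ref{id2}) holds across $S$ as an identity of currents, which proves (1).

(2) Lemma \ref{compare} with $\eps=1$, $g=G$ and $g'=H$ bounds $(1-P)\delta(G,H)$ above by a function in $L^q$. So $\delta(G,H)$ is bounded, by Lemma \ref{max}. Since $F_G\in L^2$, the estimate (\ref{tube}) holds for this pair as well. Hence
$$4\pi^2\big(e(H)-e(G)\big)=\int_X\gamma\wedge i\partial\db\omega^{n-2}.$$
Integrate (\ref{id1}) against $\chi_r\omega^n$ and let $r\to0$. The term $P|s|^2$ disappears by the Gauduchon condition. This gives $\|\gamma\|_{L^1}\leq C(\|F_G\|_{L^1}+\|K_H\|_{L^1})\sup|s|$.
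\end{proof}

\subsection{The perturbed equation}

For K\"ahler metrics the next estimate is in \cite{BS} and \cite{JW}. We include a blow-up proof in the manner of \cite{D}.

\begin{lm}\label{interior}
Consider a set of smooth metrics $H$ on the trivial bundle over a ball, with $\delta(1,H)$ and $|K_H|$ uniformly bounded. Then this set is bounded in $W^{2,p}$ on smaller balls, for every $p<\infty$.
\end{lm}
\begin{proof}
We have $|PH|\leq C(1+|\nabla H|^2)$, so an interior gradient bound suffices. If it fails, rescale at points where the product of $|\nabla H|$ and the distance to the boundary of a slightly smaller ball is maximal. The rescaled metrics subconverge in $C^1_{\rm loc}$ to a non-constant solution of $K_H=0$ on flat $\C^n$, with $\delta(1,H)$ bounded.

The bounded function $\tr H$ satisfies $P\tr H\geq c|\nabla H|^2$. Hence $\int|z|^{2-2n}|\nabla H|^2<\infty$, and $r^{2-2n}\int_{B_r}|\nabla H|^2\to0$ as $r\to\infty$. Let $H_r$ be the mean of $H$ on $B_r$. By the Poincar\'e inequality, the mean of $\delta(H_r,H)$ on $B_r$ tends to 0. This function is subharmonic, by Lemma \ref{compare} with $\eps=\lambda=0$. So its supremum on $B_{r/2}$ tends to 0. Thus $H$ is constant, a contradiction.
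\end{proof}

\begin{pr}\label{resolvent}
For every moderate metric $g$ and every $\eps>0$ there is a unique moderate metric $H=R_\eps g$ with $\Psi_g(H)=0$. It is admissible.
\end{pr}
\begin{proof}
On a compact Gauduchon manifold with non-empty smooth boundary, the equation $\Psi_g(H)=0$ has a smooth solution equal to $g$ on the boundary \cite[Theorem 5.1]{ZZZ}. Let $H_j$ be these solutions on an exhaustion of $X\setminus\Sing\cF^\we$.

Let $h$ be a reference metric of $\cF^\we$. Lemma \ref{compare} and (\ref{ref}) give
$$(\eps-P)\,\delta(h,H_j)\leq\eps\,\delta(h,g)+|K_h-\lambda|\leq-C\varphi+C_2P\varphi.$$
Recall that $P\varphi$ is bounded below. If $a$ and then $a'$ are chosen large, the function $a'-a\varphi$ is a supersolution of this inequality and dominates $\delta(h,g)$. Hence $\delta(h,H_j)\leq a'-a\varphi$.

By Lemma \ref{interior} and elliptic regularity, a subsequence converges to a moderate solution. Its mean curvature has logarithmic growth, so it is admissible. Uniqueness follows from Lemmas \ref{compare} and \ref{max}.
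\end{proof}

\subsection{Estimates for metrics of small energy}

For an admissible metric $H$ on a reflexive sheaf $\cE$ put
$$\Theta(x,r):=r^{4-2n}\int_{B(x,r)}|F_H|^2+r^{4-4n/q}\|K_H\|^2_{L^q}.$$
Parts (1) and (2) below adapt well-known arguments; see \cite{CW1} for smooth Hermite-Einstein connections and for Uhlenbeck's continuity method. The use of $\db$-estimates in (3) follows an idea of \cite{GSTW}.

\begin{pr}\label{epsreg}
There are positive constants $C$, $\eps_0$, $r_0$, depending only on $(X,\omega)$, $q$ and the rank, such that for $R\leq r_0$ the following hold.
\begin{enumerate}
\item $\Theta(x,r)\leq C\Theta(x,R)$ for $r\leq R$.
\item If $\Theta(x,R)\leq\eps_0$ and $\cE$ is locally free on $B(x,R)$, then
$$R^{2-2n/q}\|F_H\|_{L^q(B(x,R/8))}\leq C\Theta(x,R)^{1/2}.$$
\item If $\Theta(x,R)\leq\eps_0$ and $H$ is Hermite-Einstein, then $\cE$ is locally free on $B(x,R/2)$.
\end{enumerate}
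\end{pr}
\begin{proof}
Write $F=F_H$ and $K=K_H$.

(1) We may assume $n\geq3$. Choose coordinates centred at $x$ whose Euclidean form $\beta$ equals $\omega$ at $x$. It suffices to treat Euclidean balls. Note that $|\Lambda_\beta F|\leq|K|+C|z||F|$. Put
$$I(r):=r^{4-2n}\int_{B_r}\tr(F\wedge F)\wedge\beta^{n-2}.$$
Since $\tr(F\wedge F)$ is closed, Lelong's formula gives
$$I(R)-I(r)=c\int_{B_R\setminus B_r}\tr(F\wedge F)\wedge(i\partial\db\log|z|^2)^{n-2},\qquad c>0.$$
At a given point, rotate the coordinates so that $z=(|z|,0,\dots,0)$, and let $F_{j\bar l}$ be the coefficients of $iF$. Up to a positive constant, the integrand is $|z|^{4-2n}$ times
$$\sum_{j\geq2}\big(|F_{1\bar j}|^2-\tr(F_{1\bar1}F_{j\bar j})\big)\geq|F_{1\bar1}|^2-|F_{1\bar1}||\Lambda_\beta F|\geq-\tfrac14|\Lambda_\beta F|^2.$$
Now use (\ref{HR}) for $\beta$, H\"older's inequality for the term $|z|^{4-2n}|K|^2$, and a dyadic decomposition for the term $|z|^{6-2n}|F|^2$. For $r\leq t\leq R\leq r_0$ we get
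$$\Theta(x,t)\leq C\Theta(x,R)+CR^2\sup_{r\leq t'\leq R}\Theta(x,t').$$
Take the supremum over $t$. For small $r_0$ the last term can be absorbed.

(2) Put $f(y,r):=r^{2-2n/q}\|F\|_{L^q(B(y,r))}$. If $f(y,r)\leq\kappa$ and $\kappa$ is small, then the rescaled connection has an Uhlenbeck gauge $d+a$ (\cite{U}, \cite{We}). In this gauge $d^*a=0$, $\|a\|_{L^\infty}\leq C\kappa$ and $\|a\|_{L^2}\leq C\|F\|_{L^2}$. The equations $d^*a=0$, $F^{0,2}=0$, $i\Lambda F=K$ form an overdetermined elliptic system for $a$. Interior estimates give $f(y,r/2)\leq C\Theta(y,r)^{1/2}$.

For $y\in B(x,R/2)$ let $\ell(y)$ be its distance to the boundary of this ball. For $0\leq t\leq1/4$ put $M(t):=\sup_yf(y,t\ell(y))$. This function is continuous, and $M(0)=0$. Each ball $B(y,t\ell(y))$ is covered by a bounded number of balls $B(y',t\ell(y')/2)$ of comparable radii. By (1) and the preceding estimate, $M(t)\leq\kappa$ therefore implies $M(t)\leq C\Theta(x,R)^{1/2}$. The last quantity is less than $\kappa$ if $\eps_0$ is small. So the bound holds up to $t=1/4$, which gives (2).

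(3) Suppose that $S=\Sing\cE$ meets $B(x,R/2)$. Near a smooth point of $S$ in this ball choose coordinates $(z,w)\in\C^m\times\C^{d}$, orthonormal at that point, with $S=\{z=0\}$. Here $m\geq3$. At a general nearby point $y\in S$, the sheaf $\cE$ is flat over $\C^d$. It also has depth at least $d+2$ at $y$, because for a reflexive sheaf the locus of depth $\leq d+1$ has dimension $\leq d-1$. Hence the restriction $\cE'$ of $\cE$ to the slice $w=w(y)$ has depth $\geq2$ at $y$, and so it is reflexive.

Rescale a very small spherical shell around $y$ in this slice to unit size. By (1) and (2), the rescaled curvature is small in $L^q$ on a fixed neighbourhood of the shell in $\C^n$. The shell is simply connected. By Uhlenbeck's theorem and elliptic regularity, it therefore carries a unitary frame $(f_j)$ whose connection form $a$ is as $C^1$-small as we wish, provided $\eps_0$ is small.

Since $m\geq3$, the $(0,1)$-forms $v$ on the shell which lie in the domains of $\db$ and $\db^*$ satisfy \cite{Sh}
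$$\|v\|_{L^2}\leq C\big(\|\db v\|_{L^2}+\|\db^*v\|_{L^2}\big).$$
The same estimate holds for the integrable operator $\db_a=\db+a^{0,1}$. So we can solve $\db_av_j=\db_af_j$ with $\|v_j\|_{L^2}\leq C\|a\|_{L^\infty}$. By interior estimates, the holomorphic sections $f_j-v_j$ form a frame on a smaller shell.

These sections extend to sections of $\cE'$ on the ball. Their determinant vanishes nowhere, since its zero divisor would be compact. So $\cE'$ is free outside $y$, and hence free by reflexivity. By Nakayama's lemma $\cE$ is generated by $\rk\cE$ elements at $y$. It is therefore free at $y$, a contradiction.
\end{proof}

\subsection{Hermite-Einstein bundles with square integrable curvature}

\begin{lm}\label{bochner}
Let $Z\subset X$ be closed, with $\cH^{2n-4}(Z)<\infty$. Let $V$ be a Hermite-Einstein bundle on $X\setminus Z$ with constant $\lambda$ and curvature in $L^2$. Then $V$ extends to a polystable reflexive sheaf $\cV$ with $\lambda(\cV)=\lambda$. Every saturated subsheaf of slope $\mu(\cV)$ is a parallel direct summand. Every morphism between two such bundles with the same constant is parallel.
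\end{lm}
\begin{proof}
By \cite[Theorem 2 (a)]{BS}, a Hermitian holomorphic bundle with square integrable curvature on the complement of such a set extends to a reflexive sheaf, and its local sections satisfy $\log^+|s|^2\in W^{1,2}_{\rm loc}$. This statement is local and does not depend on the metric of $X$.

Let $s$ be a global section. The set $Z$ has zero capacity, so $P\log^+|s|^2\geq-|\lambda|$ on $X$, and $s$ is bounded. Outside $Z$ we have $P|s|^2=|\nabla s|^2-\lambda|s|^2$. If $\lambda\leq0$, then $|s|^2$ extends to a $P$-subharmonic function on $X$ and is constant. So $s$ is parallel if $\lambda=0$, and $s=0$ if $\lambda<0$. Applied to bundles of homomorphisms, this proves the last assertion.

Let $\cS\subset\cV$ have rank $p>0$, and give $\det\cS$ a smooth Hermite-Einstein metric. The bundle $\wedge^pV\otimes(\det\cS)^{-1}$ has a non-zero section, and its constant is $p(\lambda-\lambda(\cS))$. Hence $\lambda(\cS)\leq\lambda$. Applying this to $\cV$ and to $\cV^\vee$ gives $\lambda(\cV)=\lambda$. If $\lambda(\cS)=\lambda$, the section is parallel, so $\cS$ generically coincides with a parallel subbundle. The orthogonal projection onto this subbundle is holomorphic and extends to $\cV$. The remaining assertions follow.
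\end{proof}

\end{document}
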